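\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\renewcommand{\d}{\mathrm{d}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\E}{{\mathrm e}}
\newcommand{\iC}{{\mathrm i}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tp}{^{\mathsf T}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cR}{{\mathcal R}}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\title[The First Eigenvalue of Conformally Flat Tori]
      {On the first eigenvalue\\ of conformally flat $n$-tori}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
This note solves Berger's problem for conformally flat tori of every
dimension. The maximum of $\lambda_1\cdot\mathrm{Vol}^{2/n}$ over all
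conformally flat metrics on the $n$-torus is $4\pi^2\gamma_n$, where
$\gamma_n$ is Hermite's constant. It is attained only by the flat tori
whose dual lattices give densest lattice packings.

The result follows from a sharp upper bound for the Li--Yau conformal
volume of an arbitrary flat torus.
\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}\label{sec: intro}

\subsection{Berger's problem and conformal volume}
In 1973, Berger~\cite{Berger} asked how large the first positive
eigenvalue $\lambda_1(g)$ of the Laplacian can be on a closed connected
manifold $M$ of dimension $n\ge2$ when the volume $V(g)$ is prescribed.
Equivalently, one wants to maximize the scale-invariant quantity
$$
\bar\lambda_1(g)=\lambda_1(g)\,V(g)^{2/n}.
$$
For $n\ge3$, Colbois and Dodziuk~\cite{Colbois-Dodziuk} showed that
$\bar\lambda_1$ is unbounded on every~$M$, so the metrics have to be
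restricted. Within one conformal class, $\bar\lambda_1$ is controlled by
the conformal volume of Li and Yau~\cite{Li-Yau}, which is defined as
follows.

For a smooth map $\phi$ from $M$ to the unit sphere $(S^d,g_0)$, write
$V(\phi)$ for the volume of $\phi^*g_0$, and put
$$
V_c(\phi)=\sup_\psi V(\psi{\circ}\phi),
$$
where $\psi$ runs through the conformal automorphisms of $S^d$. The
\emph{conformal volume} $V_c\bigl(M,[g]\bigr)$ is the infimum of
$V_c(\phi)$ over all $d$ and all conformal immersions
$\phi:(M,g)\to S^d$. (When $n=2$, branch points may be allowed without
affecting anything below.) The metrics $\psi^*g_0$ are exactly those
given at $y\in S^d$ by $(1-|a|^2)(1-a{\cdot}y)^{-2}g_0$ for some
$a\in\bbR^{d+1}$ with $|a|<1$, and $a=0$ precisely when $\psi$ is an
isometry. Hence, with $\d V_\phi$ the volume element of $\phi^*g_0$,
\begin{equation}\label{eq: Vc}
V_c(\phi)=\sup_{|a|<1}\ \int_M
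\frac{(1-|a|^2)^{n/2}}{(1-a{\cdot}\phi)^n}\ \d V_\phi\,.
\end{equation}
The link with Berger's problem is the inequality
\begin{equation}\label{eq: LY}
\bar\lambda_1(g)\le n\,V_c\bigl(M,[g]\bigr)^{2/n},
\end{equation}
due to Li and Yau for $n=2$ and to El Soufi and Ilias~\cite{ESI86} in
general.

\subsection{The case of $n$-tori}
Let $T=\bbR^n/\bbZ^n$. A positive definite symmetric matrix $G$ defines a
flat metric $g_G=\sum G_{ij}\,\d x^i\d x^j$ on $T$, and every flat torus is
isometric to one of these. Write $Q[\xi]=\xi\tp Q\xi$. For $Q$ positive
definite, set
$$
m(Q)=\min_{\xi\in\bbZ^n\setminus\{0\}}Q[\xi]
\qquad\text{and}\qquad
\gamma(Q)=\frac{m(Q)}{(\det Q)^{1/n}}\,.
$$
The maximum of $\gamma$ is \emph{Hermite's constant} $\gamma_n$. It is
attained at the Gram matrices of the densest lattice packings of $\bbR^n$.
The eigenvalues of $g_G$ are the numbers $4\pi^2G^{-1}[\xi]$ with
$\xi\in\bbZ^n$, so
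\begin{equation}\label{eq: flat}
\bar\lambda_1(g_G)=4\pi^2\gamma(G^{-1})\le4\pi^2\gamma_n\,.
\end{equation}
I will call a flat torus \emph{optimal} when equality holds here, i.e.,
when its dual lattice gives a densest lattice packing.

For $n=2$, Nadirashvili~\cite{Nadirashvili} proved Berger's conjecture that
the bound $4\pi^2\gamma_2=8\pi^2/\sqrt3$ holds for all metrics on $T$.
Kang~\cite{Kang} has since found another proof. It combines the method of
El Soufi, Ilias, and Ros~\cite{ESIR} with the estimates by which
Bryant~\cite{Bryant} settled a conjecture of Montiel and
Ros~\cite{Montiel-Ros} on conformal volume.

Every metric on a surface is conformally flat, so the corresponding problem
for $n\ge3$ is to maximize $\bar\lambda_1$ over all (locally) conformally
flat metrics on $T$. The supremum is finite by the estimates of
Korevaar~\cite{Korevaar} and Hassannezhad~\cite{Hassannezhad}, whose
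constants are not sharp. El Soufi and Ilias~\cite{ESI03} bounded
$\bar\lambda_1$ on each class $[g_G]$ in terms of the lattice, and found a
family of lattices for which $g_G$ is the maximizer in its own class.
L\"u, Wang, and Xie~\cite{LWX} classified the conformally flat $3$-tori and
$4$-tori that are minimally immersed in spheres by first eigenfunctions,
and solved Berger's problem among flat metrics in these dimensions. As far
as I know, the maximum over all conformally flat metrics has not been
determined for any $n\ge3$.

The main result here (Theorem~\ref{thm: Berger}) is that, for every $n\ge2$,
\begin{equation}\label{eq: main}
\bar\lambda_1(g)\ \le\ n\,V_c\bigl(T,[g]\bigr)^{2/n}\ \le\ 4\pi^2\gamma_n
\qquad\text{for all conformally flat $g$ on $T$,}
\end{equation}
and that $\bar\lambda_1(g)=4\pi^2\gamma_n$ if and only if $(T,g)$ is an
optimal flat torus. The method also gives the exact value of
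$V_c\bigl(T,[g_G]\bigr)$ for a nonempty open set of $G$ in each dimension
(Theorem~\ref{thm: exact} and Remark~\ref{rem: extreme}).

There are two steps, modeled on those of~\cite{Bryant}.
In \S\ref{sec: balvol}, each frequency $\xi\in\bbZ^n\setminus\{0\}$ is
lifted to the matrix $\xi\xi\tp$. The ray through $G$ enters the convex
hull of these matrices at a face, and that face determines both a quadratic
form $P$ and a homothetic immersion $f$ of $(T,g_G)$ into a sphere.
In \S\ref{sec: convol}, I show that
$$
V_c(f)\le\bigl(4\pi^2\gamma(P)/n\bigr)^{n/2}.
$$
The right hand side depends only on the face, however degenerate $G$ may
be, and $\gamma(P)\le\gamma_n$. The consequences for $\lambda_1$ are drawn
in \S\ref{sec: eigen}.

\begin{remark}[The difficulty]
The bound~\eqref{eq: main} cannot be reduced to~\eqref{eq: flat} one
conformal class at a time. Narita~\cite{Narita} showed that $g_G$ does not
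maximize $\bar\lambda_1$ in its class when $\lambda_1(g_G)$ has multiplicity
two, as it does for generic $G$. For $n=2$, the nonflat maximizers were
constructed by Morozov~\cite{Morozov} and proved to be maximal by
Mukherjee~\cite{Mukherjee}. Similarly, the supremum in~\eqref{eq: Vc} for
the immersion $f$ need not occur at $a=0$. For $n=2$, Bryant located it by
means of elliptic integrals. The argument below bounds both suprema without
locating them.
\end{remark}

\section{Voronoi cones and balanced volume}\label{sec: balvol}
From now on, $n\ge2$, the letters $G$ and $P$ denote positive definite
symmetric $n$-by-$n$ matrices, and $\d x$ is Lebesgue measure on $T$, of
total mass~$1$. A smooth map $\phi:T\to S^d$ is \emph{balanced} if
$\int_T\phi\,\d x=0$. It is \emph{weakly conformal} for $g_G$ if
$\phi^*g_0=w\,g_G$ for some function $w\ge0$.

I will use Hersch's lemma~\cite{Hersch,Li-Yau} in the following form. If
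$\mu$ is a finite Borel measure on $S^d$ without atoms, then
$\int\psi\,\d\mu=0$ for some conformal automorphism $\psi$ of $S^d$. This
applies to the image of a Riemannian measure on $T$ under an immersion.

\begin{definition}
Suppose that $m(P)=1$. The finitely many $\xi\in\bbZ^n$ with $P[\xi]=1$ are
the \emph{minimal vectors} of $P$. The \emph{Voronoi cone} $\cC(P)$ is the
set of positive definite matrices that are nonnegative linear combinations
of the matrices $\xi\xi\tp$ with $\xi$ minimal.
\end{definition}

The notation $\cC(P)$ will always imply that $m(P)=1$. Any $G\in\cC(P)$ can
be written, perhaps in several ways, as
\begin{equation}\label{eq: decomposition}
G=\ell\,\sum_{j=1}^N r_j\,\xi_j\xi_j\tp,
\qquad r_j>0,\qquad \sum_{j=1}^Nr_j=1,
\end{equation}
where the $\xi_j$ are minimal vectors and $\xi_j\ne\pm\xi_k$ for $j\ne k$.
Pairing with $P$ shows that $\ell=\tr(PG)$. The $\xi_j$ span $\bbR^n$,
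since $G$ is definite. No two of them are parallel, since they have the
same $P$-length.

To~\eqref{eq: decomposition}, associate the map $f:T\to S^{2N-1}\subset\bbC^N$
given by
\begin{equation}\label{eq: f}
f(x)=\bigl(\sqrt{r_1}\,\E^{2\pi\iC\,\xi_1\cdot x},\ \ldots,\
           \sqrt{r_N}\,\E^{2\pi\iC\,\xi_N\cdot x}\bigr).
\end{equation}
It is balanced and satisfies
$f^*g_0=4\pi^2\sum r_j(\xi_j{\cdot}\d x)^2=(4\pi^2/\ell)\,g_G$, so
\begin{equation}\label{eq: V(f)}
V(f)=\left(\frac{4\pi^2}{\tr(PG)}\right)^{n/2}\sqrt{\det G}\,.
\end{equation}
Borrowing Bryant's term, I will call $f$ a \emph{fundamental immersion} for
$(G,P)$.

\begin{theorem}\label{thm: balanced}
Every $G$ lies in some Voronoi cone $\cC(P)$. If $G\in\cC(P)$ and $f$ is a
fundamental immersion for $(G,P)$, then $V(\phi)\ge V(f)$ for every
balanced, weakly conformal map $\phi:(T,g_G)\to S^d$. Consequently,
\begin{equation}\label{eq: sandwich}
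V(f)\le V_c\bigl(T,[g_G]\bigr)\le V_c(f).
\end{equation}
\end{theorem}

\begin{remark}[Sources]
The first assertion is part of Voronoi's reduction theory~\cite{Voronoi},
and I include its short proof for completeness. For $n=2$, the rest is due
to Montiel and Ros~\cite{Montiel-Ros} and to Bryant~\cite{Bryant}. In that
case the matrices $\xi\xi\tp$ lie on a circular cone in $\bbR^3$, and the
supporting plane used in~\cite{Bryant} corresponds to the form
$P[(p,q)]=p^2-pq+q^2$. Minimal immersions of the shape~\eqref{eq: f} are
studied in~\cite{LWX}.
\end{remark}

\begin{proof}
Let $\cR$ be the closed, nonempty set of symmetric matrices $Q$ such that
$Q[\xi]\ge1$ for all $\xi\in\bbZ^n\setminus\{0\}$. Each $Q\in\cR$ is
positive semidefinite, because rational directions are dense. It is in fact
definite. Otherwise the symmetric convex set $\{v\mid Q[v]<1\}$ would have
infinite volume, and by Minkowski's theorem it would contain a nonzero
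integer point.

The function $Q\mapsto\tr(QG)$ is nonnegative and proper on the positive
semidefinite matrices, so it attains its minimum over $\cR$ at some $P$.
Since $P/m(P)\in\cR$, one has $m(P)=1$. Suppose that $G\notin\cC(P)$. By
Farkas' lemma, there is a symmetric matrix $S$ with $\tr(SG)<0$ and with
$S[\xi]\ge0$ for all minimal vectors $\xi$ of $P$. There are constants
$\eta,C>0$ such that $P[\xi]\ge1+\eta$ for all other nonzero
$\xi\in\bbZ^n$, and $|S[v]|\le C\,P[v]$ for all $v\in\bbR^n$. Hence
$P+\epsilon S\in\cR$ for small $\epsilon>0$, which contradicts the choice
of~$P$. Thus $G\in\cC(P)$.

Now let $P$ be any form with $G\in\cC(P)$, and let $\phi$ be balanced, with
$\phi^*g_0=w\,g_G$. Write
$\phi=\sum_\xi\phi_\xi\,\E^{2\pi\iC\,\xi\cdot x}$, so that $\phi_0=0$ and
$\sum|\phi_\xi|^2=1$. Integrating the equations
$\partial_i\phi\cdot\partial_j\phi=w\,G_{ij}$ gives
$$
\left(\int_Tw\,\d x\right)G=4\pi^2\sum_{\xi\ne0}|\phi_\xi|^2\,\xi\xi\tp .
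$$
Pairing with $P$ and using $P[\xi]\ge1$ yields
$\tr(PG)\int_Tw\,\d x\ge4\pi^2$. By Jensen's inequality
and~\eqref{eq: V(f)},
$$
V(\phi)=\sqrt{\det G}\int_Tw^{n/2}\,\d x
\ge\sqrt{\det G}\left(\int_Tw\,\d x\right)^{n/2}\ge V(f).
$$
By Hersch's lemma, any conformal immersion becomes balanced after
composition with a suitable $\psi$. This gives the first inequality
in~\eqref{eq: sandwich}, and the second holds because $f$ is a conformal
immersion.
\end{proof}

\section{Conformal volume of the fundamental immersions}\label{sec: convol}
The aim of this section is to estimate the integral in~\eqref{eq: Vc} for
the maps~\eqref{eq: f}. It will be compared with the following model
integrals. Set
$$
k_s(\theta)=\cosh s-\sinh s\,\cos\theta>0
$$
and, for $\beta_1,\ldots,\beta_n>0$ and $s_1,\ldots,s_n\ge0$, define
\begin{equation}\label{eq: J}
J(\beta,s)=\frac{n^n\,\beta_1\cdots\beta_n}{(2\pi)^n}
\int_{[-\pi,\pi]^n}
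\frac{\d\theta_1\cdots\d\theta_n}
{\bigl(\beta_1k_{s_1}(\theta_1)+\cdots+\beta_nk_{s_n}(\theta_n)\bigr)^n}\,.
\end{equation}

\begin{lemma}\label{lem: J}
One has $J(\beta,s)\le1$. Along any sequence on which $J(\beta,s)\to1$,
one has $s_j\to0$ and $\beta_j/\beta_k\to1$ for all $j$ and $k$.
\end{lemma}

The proof is given in Appendix~\ref{app: integral}. For a form $P$ with
$m(P)=1$, put
$$
W(P)=\left(\frac{4\pi^2\gamma(P)}{n}\right)^{n/2}
    =\frac{(2\pi)^n}{n^{n/2}\sqrt{\det P}}\,.
$$

\begin{theorem}\label{thm: upper}
Let $G\in\cC(P)$, and let $f$ be a fundamental immersion for $(G,P)$. Then
$$
V_c(f)\le W(P),
$$
with equality if and only if $G$ is a multiple of $P^{-1}$. Moreover,
$V(\psi{\circ}f)<W(P)$ for every conformal automorphism $\psi$ that is not
an isometry.
\end{theorem}

\begin{remark}[Relation with the Brascamp--Lieb inequality]
The weights $p_B$ in the proof, and the determinant
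inequality~\eqref{eq: Ball}, are familiar from the work of Ball and Barthe
on the geometric Brascamp--Lieb inequality (see~\cite{Ball,Barthe}). They
become applicable to conformal volume through the splitting~\eqref{eq: split}
of the conformal factor.
\end{remark}

\begin{proof}
Rescaling $G$ does not change $f$, so assume that $\ell=1$
in~\eqref{eq: decomposition}. Then $V_c(f)$ is the supremum of
\begin{equation}\label{eq: V(a)}
V(a)=(2\pi)^n\sqrt{\det G}\ \int_T
\frac{(1-|a|^2)^{n/2}}{(1-a{\cdot}f)^n}\,\d x
\end{equation}
over $a=(a_1,\ldots,a_N)\in\bbC^N$ with $|a|<1$. Here the dot is the real
inner product on $\bbC^N$.

\smallskip
\emph{The weights.}
Call an $n$-element set $B\subset\{1,\ldots,N\}$ a \emph{basis} if the
determinant $d_B$ of the vectors $\xi_j$, $j\in B$, is nonzero. Sums and
products over $B$ will run over all bases. For $u\in\bbR^N$, write
$u_B=\prod_{j\in B}u_j$. The Cauchy--Binet formula reads
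\begin{equation}\label{eq: CB}
\det\Bigl(\sum_ju_j\,\xi_j\xi_j\tp\Bigr)=\sum_Bd_B^2\,u_B\,.
\end{equation}
Define positive numbers
$$
t_j=G^{-1}[\xi_j],\qquad \beta_j=t_j^{-1/2},\qquad c_j=r_jt_j,\qquad
p_B=\frac{d_B^2\,r_B}{\det G}\,.
$$
They satisfy
\begin{equation}\label{eq: weights}
\sum_Bp_B=1,\qquad \sum_{B\ni j}p_B=c_j,\qquad \sum_jc_j=n.
\end{equation}
The first identity is~\eqref{eq: CB} at $u=r$. The second results from
applying $u_j\,\partial/\partial u_j$ to the logarithm of~\eqref{eq: CB} at
$u=r$. The third follows from the other two.

\smallskip
\emph{Splitting the conformal factor.}
Fix $a$, put $\delta=1-|a|^2$, and define $s_j\ge0$ by
\begin{equation}\label{eq: s}
|a_j|=\sqrt{c_j\delta/n}\ \sinh s_j\,.
\end{equation}
Then $\sum_j(c_j\delta/n)\cosh^2s_j=\delta+|a|^2=1$. Since also
$\sum_jr_j=1$, the Cauchy--Schwarz inequality gives
$$
1\ge\sum_j\sqrt{r_jc_j\delta/n}\ \cosh s_j\,.
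$$
Set $\theta_j=2\pi\,\xi_j{\cdot}x-\arg a_j$, with $\arg0=0$. Then
$$
a{\cdot}f=\sum_j\sqrt{r_jc_j\delta/n}\ \sinh s_j\,\cos\theta_j\,.
$$
Subtract this from the preceding inequality and note that
$\sqrt{r_jc_j}=c_j\beta_j$. In terms of the positive functions
$X_B=\sum_{j\in B}\beta_jk_{s_j}(\theta_j)$ on $T$, the result is
\begin{equation}\label{eq: split}
\sqrt{n/\delta}\ (1-a{\cdot}f)\ \ge\ \sum_jc_j\beta_j\,k_{s_j}(\theta_j)
\ =\ \sum_Bp_BX_B\ \ge\ \prod_BX_B^{\,p_B},
\end{equation}
where the last two steps use~\eqref{eq: weights} and the weighted
arithmetic-geometric mean inequality.

\smallskip
\emph{Integration.}
For a basis $B$, the map $x\mapsto(\theta_j)_{j\in B}$ is a surjective
homomorphism from $T$ to $(\bbR/2\pi\bbZ)^n$ followed by a translation. It
therefore carries $\d x$ to the Haar probability measure, and so
$$
\int_TX_B^{-n}\,\d x=n^{-n}\,t_B^{1/2}\,J_B\,,
$$
where $J_B$ is the value of~\eqref{eq: J} at $(\beta_j,s_j)_{j\in B}$. By
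\eqref{eq: split} and H\"older's inequality with the exponents $1/p_B$,
\begin{equation}\label{eq: Holder}
\int_T\frac{\delta^{n/2}\,\d x}{(1-a{\cdot}f)^n}
\le n^{n/2}\prod_B\left(\int_TX_B^{-n}\,\d x\right)^{p_B}
= n^{-n/2}\,\prod_Bt_B^{\,p_B/2}\ \prod_BJ_B^{\,p_B}.
\end{equation}

\smallskip
\emph{Comparison with $P$.}
Let $H=\sum_jc_j\,\xi_j\xi_j\tp$, a positive definite matrix. By the
weighted arithmetic-geometric mean inequality and~\eqref{eq: CB},
\begin{equation}\label{eq: Ball}
\det G\ \prod_Bt_B^{\,p_B}\ \le\ \det G\ \sum_Bp_B\,t_B
\ =\ \sum_Bd_B^2\,c_B\ =\ \det H.
\end{equation}
Together, \eqref{eq: V(a)}, \eqref{eq: Holder}, and~\eqref{eq: Ball} give
\begin{equation}\label{eq: key}
V(a)\ \le\ W(P)\,\sqrt{\det(PH)}\ \prod_BJ_B^{\,p_B}.
\end{equation}
Because each $\xi_j$ is a minimal vector of $P$, the positive definite
matrix $P^{1/2}HP^{1/2}$ has trace $\sum_jc_j=n$. Hence $\det(PH)\le1$,
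with equality only when $H=P^{-1}$. Since $J_B\le1$ by Lemma~\ref{lem: J},
it follows that $V(a)\le W(P)$.

\smallskip
\emph{Equality.}
The $\xi_j$ span $\bbR^n$ and no two are parallel, so any two indices lie in
a common basis. If $a\ne0$, then some $s_j$ is positive. By
Lemma~\ref{lem: J}, $J_B<1$ for any basis containing $j$, and so
$V(a)<W(P)$.

Suppose that $V_c(f)=W(P)$, and choose a sequence of points $a$ along which
$V(a)\to W(P)$. By~\eqref{eq: key}, $H=P^{-1}$ and $J_B\to1$ for every $B$.
The $\beta_j$ do not depend on $a$, so Lemma~\ref{lem: J} shows that they
are all equal. Since $\sum r_jt_j=n$, this means that $t_j=n$ for all $j$,
whence $nG=H=P^{-1}$. Conversely, if $G$ is a multiple of $P^{-1}$, then
$V(f)=W(P)$ by~\eqref{eq: V(f)}.
\end{proof}

Near the case of equality, the same estimate closes the gap
in~\eqref{eq: sandwich}. This gives a local analog, in all dimensions, of
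the formula conjectured by Montiel and Ros and proved by Bryant.

\begin{theorem}\label{thm: exact}
Suppose that $P^{-1}\in\cC(P)$. Then, for all $G\in\cC(P)$ sufficiently
close to $P^{-1}$,
$$
V_c\bigl(T,[g_G]\bigr)=\left(\frac{4\pi^2}{\tr(PG)}\right)^{n/2}\sqrt{\det G}\,.
$$
\end{theorem}

\begin{proof}
Suppose not. By \eqref{eq: V(f)} and~\eqref{eq: sandwich}, and after
rescaling, there is a sequence of matrices $G\in\cC(P)$ with $\tr(PG)=1$
and $G\to P^{-1}/n$, together with fundamental immersions $f$ and points
$a$ such that $V(a)>V(0)$. I suppress the index of the sequence and keep the
notation of the previous proof. Passing to a subsequence, one may assume
that the list $\xi_1,\ldots,\xi_N$ is fixed and that $r_j\to r_j^*\ge0$.
Note that $t_j\to nP[\xi_j]=n$. Since $r_jt_j=c_j\le1$
by~\eqref{eq: weights}, it follows that $r_j^*\le1/n$.

Because $V(0)\to W(P)$, the estimate~\eqref{eq: key} forces
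$J_B^{\,p_B}\to1$ for every $B$. If $r_B^*>0$, then $p_B$ has a positive
limit, so $J_B\to1$. The vectors $\xi_j$ with $r_j^*>0$ span $\bbR^n$,
since $\sum r_j^*\,\xi_j\xi_j\tp=P^{-1}/n$, so each such $j$ lies in a basis
with $r_B^*>0$. By Lemma~\ref{lem: J} and~\eqref{eq: s}, $a_j\to0$ whenever
$r_j^*>0$. Thus $\sqrt{r_j}\,|a_j|\to0$ for every $j$, and $a{\cdot}f\to0$
uniformly on $T$. The inequality
$$
1<\frac{V(a)}{V(0)}=(1-|a|^2)^{n/2}\int_T(1-a{\cdot}f)^{-n}\,\d x
$$
now implies that $a\to0$.

Finally, $a{\cdot}f$ has mean zero and mean square
$\frac12\sum r_j|a_j|^2$, so
$$
\begin{aligned}
\frac{V(a)}{V(0)}
&=1-\frac n2\,|a|^2+\frac{n(n{+}1)}4\sum_jr_j|a_j|^2+O\bigl(|a|^3\bigr)\\
&\le1-\Bigl(\frac{n-1}4-o(1)\Bigr)|a|^2,
\end{aligned}
$$
where the constant in the $O$-term depends only on $n$. This contradicts
$V(a)>V(0)$.
\end{proof}

\section{The first eigenvalue}\label{sec: eigen}
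Every locally conformally flat metric $g$ on $T$ is, up to diffeomorphism,
conformal to some $g_G$. For $n=2$, this is uniformization. For $n\ge3$, it
comes from a theorem of Kuiper~\cite{Kuiper} (see also
Goldman~\cite{Goldman}): a closed, locally conformally flat manifold with
abelian fundamental group has a finite cover that is conformally equivalent
to the round sphere, to a flat torus, or to a Hopf manifold
$S^1\times S^{n-1}$. Since $T$ is aspherical, the second case must occur, so
the universal cover of $(T,g)$ is conformally $\bbR^n$. The nontrivial deck
transformations are similarities without fixed points, hence isometries. As
they commute, Bieberbach's theorem shows that they are translations.

\begin{theorem}\label{thm: Berger}
Let $g$ be a smooth, locally conformally flat metric on the $n$-torus~$T$,
where $n\ge2$. Then
$$
\lambda_1(g)\,V(g)^{2/n}\ \le\ n\,V_c\bigl(T,[g]\bigr)^{2/n}\ \le\ 4\pi^2\gamma_n\,.
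$$
The second inequality is an equality if and only if $(T,g)$ is conformally
equivalent to an optimal flat torus. Both are equalities if and only if
$(T,g)$ is isometric to an optimal flat torus.
\end{theorem}

\begin{proof}
The first inequality is~\eqref{eq: LY}. I recall its proof
from~\cite{Li-Yau,ESI86}, since the case of equality is needed. Given a
conformal immersion of $(T,g)$ into a sphere, use Hersch's lemma to compose
it with a conformal automorphism so that the resulting map $\phi$ satisfies
$\int_T\phi\,\d V_g=0$. Write $\phi^*g_0=w\,g$. Using the components of
$\phi$ as test functions and then applying H\"older's inequality gives
\begin{equation}\label{eq: Rayleigh}
\lambda_1(g)\,V(g)\le\int_T|\d\phi|_g^2\,\d V_g=n\int_Tw\,\d V_g
\le n\,V(\phi)^{2/n}\,V(g)^{1-2/n},
\end{equation}
which proves~\eqref{eq: LY}. If equality holds in the first step
of~\eqref{eq: Rayleigh}, then $-\Delta_g\phi=\lambda_1(g)\,\phi$. Since
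$|\phi|=1$, this gives $nw=|\d\phi|^2_g=\lambda_1(g)$, so $g$ is a constant
multiple of $\phi^*g_0$.

One may assume that $g\in[g_G]$. By Theorem~\ref{thm: balanced}, $G$ lies in
some $\cC(P)$. Let $f$ be a fundamental immersion for $(G,P)$. By
Theorem~\ref{thm: upper},
\begin{equation}\label{eq: chain}
n\,V_c\bigl(T,[g]\bigr)^{2/n}\le n\,V_c(f)^{2/n}
\le4\pi^2\gamma(P)\le4\pi^2\gamma_n\,.
\end{equation}
If the two ends of~\eqref{eq: chain} agree, then $\gamma(P)=\gamma_n$ and,
by Theorem~\ref{thm: upper}, $G^{-1}$ is a multiple of $P$. Thus $g_G$ is
optimal. Conversely, if $g_G$ is optimal, then~\eqref{eq: LY} applied to
$g_G$ shows that the two ends agree.

Suppose, finally, that $\bar\lambda_1(g)=4\pi^2\gamma_n$. Then $g_G$ is
optimal, by what has just been shown. Apply~\eqref{eq: Rayleigh} to
$\phi=\psi{\circ}f$, with $\psi$ given by Hersch's lemma. Since
$n\,V(\phi)^{2/n}\le4\pi^2\gamma(P)\le4\pi^2\gamma_n$, equality holds
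throughout~\eqref{eq: Rayleigh}, and $V(\psi{\circ}f)=W(P)$. By
Theorem~\ref{thm: upper}, $\psi$ is an isometry. Hence $g$ is a constant
multiple of $f^*g_0$, and therefore of $g_G$. The converse is immediate
from~\eqref{eq: flat}.
\end{proof}

\begin{remark}[Explicit values]
The densest lattice packing is known, and is unique up to similarity, for
$n\le8$ (see~\cite{Conway-Sloane}) and for $n=24$~\cite{Cohn-Kumar}. In
these dimensions, Theorem~\ref{thm: Berger} gives a unique conformally flat
maximizer up to isometry and scale.
$$
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccccccc}
n&2&3&4&5&6&7&8&24\\ \hline
\text{dual lattice}&A_2&A_3&D_4&D_5&E_6&E_7&E_8&\text{Leech}\\
\max\bar\lambda_1/(4\pi^2)&2/\sqrt3&2^{1/3}&2^{1/2}&2^{3/5}
 &2/3^{1/6}&2^{6/7}&2&4
\end{array}
$$
The column $n=2$ is Nadirashvili's theorem. In general, Berger's problem for
conformally flat $n$-tori is equivalent to the lattice packing problem in
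$\bbR^n$.
\end{remark}

\begin{remark}[Local maxima]\label{rem: extreme}
The proof of Theorem~\ref{thm: Berger} applies to each Voronoi cone
separately. If $g\in[g_G]$ and $G\in\cC(P)$, then
$$
\bar\lambda_1(g)\le4\pi^2\gamma(P),
$$
with equality only when $g$ is a constant multiple of $g_{P^{-1}}$.
Voronoi~\cite{Voronoi} proved that a form $P$ with $m(P)=1$ is a local
maximum of $\gamma$ exactly when it is perfect and eutactic, i.e., when
$P^{-1}$ is an interior point of $\cC(P)$ in the space of symmetric
matrices. Thus each locally densest lattice yields a flat metric that
maximizes $\bar\lambda_1$ over all metrics in an open set of flat conformal
classes, namely those coming from the interior of $\cC(P)$. For such $P$,
the formula of Theorem~\ref{thm: exact} holds on a full neighborhood
of~$P^{-1}$.
\end{remark}

\appendix
\section{An integral inequality}\label{app: integral}
This appendix proves Lemma~\ref{lem: J}. Since
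$$
k_s(\theta)=\E^{-s}\cos^2(\theta/2)+\E^{s}\sin^2(\theta/2),
$$
the diffeomorphism $\theta\mapsto\varphi$ of $(-\pi,\pi)$ defined by
$\tan(\varphi/2)=\E^s\tan(\theta/2)$ satisfies
$\d\varphi=\d\theta/k_s(\theta)$. Its inverse is obtained by replacing $s$
with $-s$, so
$$
\frac{\d\theta}{\d\varphi}=k_s(\theta)=\frac1{\cosh s+\sinh s\,\cos\varphi}\,.
$$
Make this substitution in each variable of~\eqref{eq: J}, and set
$$
y_j=\beta_jk_{s_j}(\theta_j)=\frac{b_j}{1+\tau_j\cos\varphi_j}\,,
\qquad\text{where}\qquad
b_j=\frac{\beta_j}{\cosh s_j}\,,\quad\tau_j=\tanh s_j\,.
$$
Then $\beta_j\,\d\theta_j=y_j\,\d\varphi_j$, and hence
\begin{equation}\label{eq: Jnew}
J=\frac1{(2\pi)^n}\int_{(-\pi,\pi)^n}
\frac{n^n\,y_1\cdots y_n}{(y_1+\cdots+y_n)^n}\ \d\varphi_1\cdots\d\varphi_n\,.
\end{equation}
By the arithmetic-geometric mean inequality, the integrand lies in $[0,1]$,
so $J\le1$.

The integrand is unchanged when all the $b_j$ are multiplied by the same
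positive number, so one may normalize them by $\sum b_j=1$. The right hand
side of~\eqref{eq: Jnew} is then defined on the compact set
$$
K=\bigl\{(b,\tau)\ \big|\ b_j\ge0,\ \textstyle\sum b_j=1,\ 0\le\tau_j\le1\bigr\}.
$$
For each $\varphi\in(-\pi,\pi)^n$, the integrand is continuous on $K$ with
values in $[0,1]$. By dominated convergence, $J$ is continuous on $K$.

If $J=1$ at a point of $K$, then $y_1=\cdots=y_n$ for all $\varphi$. Since
$y_j$ depends only on $\varphi_j$ and $n\ge2$, the common value is constant.
It is positive, because some $b_j$ is positive. Thus $\tau_j=0$ and
$b_j=1/n$ for all $j$. So $J$ takes the value $1$ at only this one point of
$K$, and any sequence in $K$ along which $J\to1$ converges to it. In the
original variables, this says that $s_j\to0$ and
$$
\frac{\beta_j}{\beta_k}=\frac{b_j\cosh s_j}{b_k\cosh s_k}\longrightarrow1,
$$
which completes the proof of Lemma~\ref{lem: J}.

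\end{document}
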